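\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathcal F}\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The analytic Framing Principle and Lott's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a real characteristic class of smooth bundles which is stable and additive under gluing is a Becker--Gottlieb transfer. This gives a Framing Principle for the Bismut--Lott torsion form, with no condition on monodromy or transversality. In particular, analytic torsion and higher Franz--Reidemeister torsion differ by an explicit tangential class whenever the latter torsion is defined. We also show that Lott's secondary index conjecture is true after inverting $2$ and false integrally.
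\end{abstract}

\maketitle

\section*{Introduction}

Let $M\to E\xrightarrow{p}B$ be a smooth bundle of compact manifolds. We write $T^vE$ for its vertical tangent bundle and $tr=tr^E_B$ for its transfer. Cohomology has real coefficients unless others are shown, and $n=2k>0$. For a real vector bundle $V$ let
\[
 z_k(V)=(-1)^j\zeta(2j+1)\,\tfrac12ch_{2j}(V\otimes\CC)\quad(k=2j),
 \qquad z_k(V)=0\quad(k\text{ odd}).
\]

\subsection{Framing Principle}

Let $\F$ be a unitary flat bundle of rank $r$ on $E$. Let $f$ be a fiberwise oriented generalized Morse function (GMF), with singular set $\Sigma(f)$, stable negative eigenspace bundle $\gamma_f$ and push-down operator $p_*$. Igusa's Framing Principle \cite[\S4.4]{I05} computes the higher Franz--Reidemeister (FR) torsion:
\begin{equation}\label{FP}
 \tau_k(E;\F)=\tau_k(C_*(f;\F))+r\,p_*z_k(\gamma_f).
\end{equation}
It requires $\pi_1B$ to act trivially on $H_*(M;\F)$, or unipotently if $r=1$. We then call $(E,\F)$ \emph{admissible}.

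The Bismut--Lott torsion form $\T_k(E;\F)$ \cite{BL} exists for every flat bundle with a metric. In Section~\ref{s1} we attach to $f$ a form $T_k(f;\F)$ in the same generality. It is the regulator of the Morse complex plus a Mathai--Quillen term, which is absent if the metric is parallel. With the normalization given there, our main theorem reads as follows.

\begin{thm}[analytic Framing Principle]\label{A}
Let $E\to B$ have closed fibers, let $\F$ be any flat complex vector bundle of rank $r$ with a Hermitian metric, and let $f$ be a fiberwise oriented GMF. Suppose that $f$ is framed or that the metric is parallel. Then, modulo exact forms,
\[
 \T_k(E;\F)=T_k(f;\F)+r\,p_*z_k(\gamma_f)-\frac r2\,tr\,z_k(T^vE).
\]
\end{thm}

Framed functions always exist \cite{EM}. So the theorem computes the torsion form of every flat bundle in positive degrees, as Bismut and Zhang \cite{BZ} did in degree zero. In the admissible case $\T_k$ determines a class $\tau_k^{an}$, and $T_k(f;\F)$ gives $\tau_k(C_*(f;\F))$.

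\begin{thm}[higher Cheeger--M\"uller theorem]\label{B}
For every admissible $(E,\F)$ with closed fibers,
\[
 \tau_k^{an}(E;\F)=\tau_k(E;\F)-\frac r2\,tr\,z_k(T^vE).
\]
\end{thm}

Theorem~\ref{B} was announced by Goette \cite[Thm.~5.5]{G09}, with the proof deferred. The proofs that I know make further assumptions. Bismut--Goette \cite{BG} and Goette \cite{G} assume a fiberwise Morse function. Puchol--Yan \cite{PY} allow birth-death points, with unitary coefficients and fiberwise Thom--Smale transversality. Puchol--Zhang--Zhu \cite{PZZ2} treat trivial coefficients. They also treat finite holonomy when $\pi_1B$ is finite and the fiber is simple. They combine their gluing formula \cite{PZZ1} with the axioms of Igusa \cite{I08} and Ohrt \cite{O1}. We follow that plan, using a new uniqueness theorem.

\subsection{Transfer theorem}

Fix a space $X$. Consider classes $\Delta(E,\phi)\in H^n(B)$, natural under pull-back, which are defined for \emph{all} smooth bundles with compact fibers and all maps $\phi:E\to X$. Corners are always rounded. We call $\Delta$ \emph{stable} if $\Delta(E\times I)=\Delta(E)$. We call it \emph{additive} if $\Delta(\emptyset)=0$ and
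\[
 \Delta(E_1\cup_{E_0}E_2)=\Delta(E_1)+\Delta(E_2)-\Delta(E_0)
\]
whenever $E_0$ is a compact codimension $0$ subbundle of both vertical boundaries. For a vector bundle $V$ over $Y$ and a map $\psi:Y\to X$, let $c(V,\psi)\in H^n(Y)$ be the value of $\Delta$ on the disk bundle $D(V)\to Y$.

\begin{thm}[transfer theorem]\label{C}
If $\Delta$ is stable and additive, then $\Delta(E,\phi)=tr\,c(T^vE,\phi)$.
\end{thm}

Unlike the theorems of \cite{I08,O1}, this assumes no transfer or continuity axiom and nothing about fundamental groups. It does not apply to $\tau_k$, which is not defined on all bundles. It does apply to the difference of two torsion forms.

\subsection{Lott's conjecture}

Let $\Lambda$ be a regular Noetherian ring with a complex representation which is flat over $\Lambda$. Lott \cite{L} defined a group $\overline K{}^0_\Lambda(E)$ of virtual local systems with trivialized Borel classes, and an analytic push-forward $p_!$ on it. He conjectured that $p_!$ corresponds to the transfer in the cohomology theory $\mathbb F_\Lambda$ given by the homotopy fiber of the regulator on $K(\Lambda)$. Let $a:H^{even}(B)\to\mathbb F_\Lambda^0(B)$ be the boundary map, and put $z=\sum_{k>0}z_k$.

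\begin{thm}[secondary index theorem]\label{D}
Let $B$ and $M$ be connected, with $M$ closed. If $x\in\overline K{}^0_\Lambda(E)$ has complex virtual rank $r$, then
\[
 p_!x-tr\,x=a\Big(\frac r2\,tr\,z(T^vE)\Big)\in\mathbb F^0_\Lambda(B).
\]
This element is killed by a power of $2$. It is zero if $r=0$ or $\dim M$ is odd. It is nonzero for $\Lambda=\ZZ$, the trivial local system, and a linear $\RR P^4$-bundle over $S^4$.
\end{thm}

The same example disproves the transfer index conjecture of Bunke and Gepner \cite{BuG}.

Outline:
\begin{enumerate}
\item Torsion forms
\item Proof of the transfer theorem
\item Proof of the Framing Principle
\item Application to Lott's conjecture
\end{enumerate}

\section{Torsion forms}\label{s1}

\begin{enumerate}
\item The regulator
\item Axioms
\item Analytic torsion
\item Torsion of a GMF
\item Smooth torsion
\end{enumerate}

\subsection{The regulator}

For a flat bundle $V$ with a metric, let $b(V)$ be its Kamber--Tondeur form of degree $n+1$. For graded bundles take the alternating sum. We multiply the Kamber--Tondeur and torsion forms of \cite{BL} by $-(8\pi)^kk!/(2k+1)!$. This is the normalization of \cite{PZZ2}, rescaled to match $\tau_k$.

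Let $\G(B)$ be the groupoid of closed $(n+1)$-forms on $B$, where an arrow $\alpha\to\beta$ is an $n$-form $\theta$, modulo exact forms, with $d\theta=\alpha-\beta$. We identify it with the fundamental groupoid of the space of maps $B\to K(\RR,n+1)$. Parallel arrows differ by an element of $H^n(B)$. Since framed bordism is rationally homology, they can be compared over \emph{test bases}, that is, closed stably framed $n$-manifolds.

The form $b$ is natural and additive, and metrics form a contractible space. Group completion therefore gives a map of spectra
\[
 \reg:K(\CC)\to\Sigma^{n+1}H\RR
\]
with natural additive isomorphisms $\reg[V]\cong b(V)$ in $\G(B)$. This is the construction of the Borel regulator used in \cite{BuG}.

By a \emph{family} over $B$ we mean a homotopy coherent local system. Let $C$ be a family of perfect complexes, with a metric on its cohomology $H$. The truncation filtration gives an isomorphism $\reg[C]\cong b(H)$.

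The indecomposable exact triangles of perfect complexes are the rotations $U_m$, $m\in\ZZ$, of $\CC=\CC\to0$. We number them so that $U_{m+3}=U_m[1]$ and so that $\Hom(U_m,U_{m'})$ is $\CC$ for $m'=m,m+1$ and zero otherwise.

\begin{lem}[splitting principle]\label{split}
A real characteristic class of families of exact triangles is determined by its values on the families $\bigoplus V_m\otimes U_m$, where the $V_m$ are flat bundles.
\end{lem}

\begin{proof}
This is the usual ``center kills'' argument. Let $U=\bigoplus\CC^{r_m}\otimes U_m$, and let $L=\prod GL_{r_m}(\CC)$ with the discrete topology. The map $BL\to B\Aut(U)$ has a retraction, given by the images of the maps in the long exact sequence. The fiber $N$ of this retraction is nilpotent. Its homotopy groups are sums of groups $\Hom(\CC^{r_m},\CC^{r_{m'}})$ with $m'>m$.

The central element $s=(2^m)_m\in L$ acts on such a summand by $2^{m'-m}$. By induction up a principal Postnikov tower of $N$, each $H_q(N;\QQ)$ with $q>0$ is killed by a polynomial in $s$ with roots in $\{2,4,8,\dots\}$. Thus $s-1$ is invertible on $H_*(L;H_q(N;\QQ))$. It is also zero there, because $s$ is central. So $BL\to B\Aut(U)$ is a rational homology equivalence.
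\end{proof}

\begin{lem}[additivity]\label{add}
For a family of exact triangles $C'\to C\to C''$, the additivity isomorphism $\reg[C']+\reg[C'']\to\reg[C]$ corresponds to the Bismut--Lott torsion form of the long exact cohomology sequence.
\end{lem}

\begin{proof}
The difference is a characteristic class. It is independent of the metrics by naturality over $B\times I$. Both terms vanish on $\bigoplus V_m\otimes U_m$ with the orthogonal sum metrics. Apply Lemma~\ref{split}.
\end{proof}

Both lemmas also hold for $k=0$. We will use three further observations.

First, a homotopy cartesian square gives an additivity isomorphism. By the $3\times3$ relation in $K$-theory, it can be computed either from the Mayer--Vietoris triangle or from the equivalence of the two horizontal fibers.

Second, let $W$ be a constant exact sequence with constant metrics. Then $V\otimes W$ has exact torsion form in degree $n>0$. Indeed, deform the metrics of $W$ to split ones. The transgression is a multiple of $\mathrm{Tr}\,\omega^n$, where $\omega=g^{-1}\nabla g$ for the metric $g$ of $V$, and this trace is zero.

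Third, suppose that $H$ is filtered by flat subbundles with unitary quotients. The torsion forms of the resulting short exact sequences give an arrow $u(H):b(H)\to0$, which is independent of choices \cite[\S1]{PZZ2}. Passing to the conjugate dual changes the sign of $b$. By Lemma~\ref{split} it changes the sign of the torsion of a short exact sequence. Hence
\begin{equation}\label{udual}
 u(\overline H{}^*)=-u(H).
\end{equation}
If $(E,\F)$ is admissible with fiberwise cohomology $H$, then by definition $\tau_k^{an}=[\T_k+u(H)]$.

\subsection{Axioms}

We use two kinds of coefficients.
\begin{itemize}
\item[(I)] Flat bundles $\F$ with a metric.
\item[(II)] $\ZZ/2$-graded flat bundles $\F$ with a metric and an arrow $\eta:b(\F)\to0$.
\end{itemize}
Up to homotopy, each kind is classified by maps to a space $X$. In case (I) it is $X_I=\coprod_r BGL_r(\CC)^\delta$. In case (II) it is the homotopy fiber of the difference of regulators $X_I\times X_I\to K(\RR,n+1)$.

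Let $C(E)$ be the family of cochain complexes $C^*(E_t;\F)$. A vertical metric and a horizontal distribution give an Euler form $e$ of $T^vE$. It is twisted by the orientation line, and is zero if $\dim M$ is odd.

\begin{defn}[torsion form]\label{tf}
A \emph{torsion form of weight} $\lambda$, for one kind of coefficients, is a natural arrow
\[
 T(E):\int_{E/B}e\wedge b(\F)\longrightarrow\reg[C(E)],
\]
defined for bundles with closed fibers, which has the following properties over test bases.
\begin{itemize}
\item[(T1)] Let $E=E_1\cup_{E_0}E_2$, with product data near $E_0$. Choose metrics on the fiberwise cohomology of $E_0,E_1,E_2$. By Mayer--Vietoris, $T(E)$ becomes a number. This number is a sum $A(E_1)+A'(E_2)$, where each term depends only on that piece, with the data on it and on its boundary.
\item[(T2)] $T(E\times S^j)=\chi(S^j)T(E)$ for $j=1,2$, with product data.
\item[(T3)] Let $V$ be an oriented Euclidean bundle of even rank with a connection, and let the coefficients be pulled back from $B$. With product metrics on cohomology,
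\[
 T(S(V\oplus\RR))+T(S(V))=\lambda\,\rk\F\;z_k(V).
\]
\end{itemize}
\end{defn}

\subsection{Analytic torsion}

\begin{prop}[analytic torsion]\label{an}
$\T_k$ is a torsion form of weight $-1$.
\end{prop}

\begin{proof}
Bismut and Lott prove $d\T_k=\int e\wedge b(\F)-b(H)$, for the $L^2$ metric on $H$. So $\T_k$ is an arrow of the required kind.

The gluing formula \cite[Thm.~0.1]{PZZ1} holds for all flat bundles. It says that $\T_k(E)$ plus the torsion of the Mayer--Vietoris sequence equals
\[
 \T_k(E_1)+\T_k(E_2)-\T_k(E_0\times I)
\]
modulo exact forms. Here the pieces overlap in the collar $E_0\times I$ and carry absolute boundary conditions. With Lemma~\ref{add} this gives (T1).

The product formula \cite[Prop.~3.28]{BL} says that the torsion of $E\times_BE'$ with coefficients $\F\otimes\F'$ is
\[
 \chi(M')\rk\F'\,\T_k(E;\F)+\chi(M)\rk\F\,\T_k(E';\F').
\]
It gives (T2). With $E'=B$, it reduces (T3) to trivial coefficients. The torsion form vanishes for oriented even dimensional fibers and unitary coefficients \cite[Thm.~3.26]{BL}. Finally, $[\T_k(S(V))]=-z_k(V)$. This is Bunke's computation \cite{Bu}. In our normalization it is \cite[Thm.~0.1]{PZZ2} together with \cite[\S4.1]{I05}.
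\end{proof}

\subsection{Torsion of a GMF}

We need the following results of Igusa and Klein \cite[Chs.~1, 2, 5]{I02}. Summaries are in \cite[\S2]{I05} and \cite[\S3]{O2}.

\begin{thm}[Igusa--Klein]\label{IK}
For a space $Y$ with a flat bundle $\F$ there is a simplicial Waldhausen category $\K(Y)$, natural in $Y$. Its objects are complexes filtered by a finite graded poset over $Y$, the layer of an element $y$ being $\F_y$ in degree $\deg y$.
\begin{enumerate}
\item Subfunctors give cofibrations, and the underlying complex is an exact functor.
\item Taking the underlying signed set over $Y$ gives $K(\K(Y))\simeq Q(Y_+)$. The inverse is induced by the one-element posets.
\item For $Y=BU(r)^\delta$, the acyclic objects give the homotopy fiber of $K(\K(Y))\to K(\CC)$. This is the space $|\mathcal Wh^h_\bullet(M_r(\CC),U(r))|$. The universal class $\tau_k$ on it is additive under direct sum, and restricts to a multiple of the Borel regulator on $K_{n+1}(\CC)$.
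\end{enumerate}
\end{thm}

We apply this to $\overline\F{}^*$ and write $\xi^\vee$ for the conjugate dual of a family $\xi$. Thus the Morse complex $C_*(f)=C_*(f;\overline\F{}^*)$ has $C_*(f)^\vee\simeq C(E)$. In the unitary case $\overline\F{}^*=\F$.

The signed set of $\xi$ is a map $B\to Q(Y_+)$. It defines a push-down $p_*$ in every cohomology theory. By (2) there is a homotopy $p_*[\F]\simeq[\xi^\vee]$ in $K(\CC)$, and hence an arrow
\[
 T(\xi):p_*b(\F)\to\reg[\xi^\vee].
\]
By (1) it is additive for extensions. Suspension changes its sign: suspension is an exact functor, so by (2) this can be checked on one-element posets, where it is the definition of the sign.

Let $\psi$ be the pull-back under $\nabla f$ of the Mathai--Quillen current of $T^vE$ \cite[\S3]{BZ}. Thus $d\psi=e-\delta_{\Sigma(f)}$. Fiber integration of $\psi\wedge b(\F)$ defines an arrow
\[
 \mu(f):\int_{E/B}e\wedge b(\F)\to p_*b(\F).
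\]
Here is the precise meaning. Pull back to a test base $N\to B$ in general position. Then $\Sigma(f)$ has dimension $n$, so $b(\F)$ restricts to zero on it. Both objects are therefore canonically zero, and we require $\mu(f)$ to be the number $\int_{E|N}\psi\wedge b(\F)$. Some arrow between the two objects exists over $B$, since $p_*=tr$ in cohomology \cite[\S4.3]{I05}. By Stokes' theorem, its values differ from the required ones by a bordism invariant of $N\to B$. This is a class in $H^n(B)$, and we correct the arrow by it.

\begin{defn}[torsion of a GMF]
$T_k(f;\F)=\mu(f)+T(C_*(f))$. We regard it as a form by using the $L^2$ metric on cohomology.
\end{defn}

By \cite{EM}, a fiberwise framed function given near a closed set extends to all of $E$. So framed functions exist and are unique up to homotopy. Naturality over $B\times I$ shows that $T_k(f;\F)$ is the same for all framed $f$.

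\begin{prop}[Morse torsion]\label{morse}
For $f$ framed, $T_k(f;\F)$ is a torsion form of weight $0$ for coefficients {\rm(I)}.
\end{prop}

\begin{proof}
(T1) Choose framed functions on $E_1$ and on $(E_2,E_0)$ which equal the collar coordinate near $E_0$, and stack them. The first complex is a subfunctor of $C_*(f)$ and the second is the quotient \cite[\S3.4]{I05}. So $T(C_*(f))$ splits as required. So does the integral $\mu(f)$.

(T2) Add to $f$ a large multiple of the height function of $S^j$. The new complex is an extension of $C_*(f)$ by $\Sigma^jC_*(f)$ \cite[\S3.6]{I05}, and its cohomology sequence is split. So $T(C_*(f))$ is multiplied by $\chi(S^j)$. The Mathai--Quillen current of the product is $\psi\wedge e'\pm\delta_{\Sigma(f)}\wedge\psi'$ modulo exact currents. The second term contributes nothing, since $b(\F)$ vanishes on $\Sigma(f)$. So $\mu$ is also multiplied by $\chi(S^j)$.

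(T3) Here $b(\F)=0$, because it is pulled back from an $n$-manifold. So $\mu=0$, and $T(C_*(f))$ is independent of the framed function for bundles with boundary as well. Put $D=D(V)$ and $S=S(V)$. Stacking and positive suspension \cite[\S2.10]{I05} give
\[
 T(S(V\oplus\RR))=T(D)+T(D,S),\qquad T(D)=T(S)+T(D,S).
\]
The long exact sequences contribute nothing, since each is $\F$ tensored with a constant sequence. The framed function $\|x\|^2$ gives $T(D)=0$.
\end{proof}

\subsection{Smooth torsion}

This subsection is needed only for Theorem~\ref{D}. The Dwyer--Weiss--Williams theorem \cite{DWW} gives a natural homotopy from
\[
 B\xrightarrow{tr}Q(E_+)\to A(E)
\]
to the $A$-theory Euler characteristic. We use its construction in \cite{BDW}, where each fiber is thickened to a partition. By construction it is unchanged when $E$ is replaced by a linear disk bundle over $E$, and it is tautological for $E=B$. Suppose that $E=E_1\cup_{E_0}E_2$ has closed fibers. Then there is a homotopy $tr_E\simeq tr_{E_1}+tr_{E_2}-tr_{E_0}$ in $Q(E_+)$ which covers the additivity homotopy in $A(E)$ \cite[\S5]{BDKW}.

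Cochains with coefficients in $\F$ define a map $A(E)\to K(\CC)$. For coefficients (II), $\eta$ trivializes $\reg$ on $E$ and therefore on $Q(E_+)$. We obtain an arrow $\Theta(E):\reg[C(E)]\to0$. Put
\[
 T^{sm}(E)=\int_{E/B}e\wedge\eta-\Theta(E).
\]

\begin{prop}[smooth torsion]\label{sm}
$T^{sm}$ is a torsion form of weight $0$ for coefficients {\rm(II)}.
\end{prop}

\begin{proof}
The facts just quoted give $\Theta(E)=\Theta(E_1)+\Theta(E_2)-\Theta(E_0)$, and hence (T1). They also give $\Theta(E\times D^j)=\Theta(E)$ and $\Theta(D(V))=\eta$. Cutting spheres into hemispheres gives (T2) and (T3). In (T3), the two $\Theta$ terms add up to $2\eta$, and so do the two Euler integrals.
\end{proof}

\section{Proof of the transfer theorem}\label{s2}

\begin{enumerate}
\item Reduction
\item Homotopy invariance
\item Free families
\item Resolution lemma
\item Closed fibers
\end{enumerate}

As in \cite{I08}, we first make $\Delta$ a fiber homotopy invariant and then decompose the fiber. The new step is Lemma~\ref{res}, which decomposes a family with arbitrary monodromy.

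By naturality, $\Delta$ is homotopy invariant in $\phi$ and extends to bases which are finite complexes. It vanishes on constant families, since $n>0$. We may pull back along any map of bases which is onto in rational homology.

\subsection{Reduction}

The class $tr\,c(T^vE,\phi)$ is stable and additive, and it agrees with $\Delta$ on linear disk bundles. Subtracting it, we may assume that $c=0$. We must show that $\Delta(E_*,\phi_*)=0$ for any given bundle, and we may take $E_*$ connected.

For a bundle $E$ with a map $\psi:E\to E_*$, put
\[
 \Delta_0(E,\psi)=\Delta\big(D(\nu_E\oplus\psi^*T^vE_*),\phi_*\psi\big).
\]
Here $\nu_E$ is the stable vertical normal bundle, and the disk bundle is viewed over the base of $E$. Then $\Delta_0$ is additive, and $\Delta_0(E_*,id)=\Delta(E_*,\phi_*)$. Replacing $(X,\Delta)$ by $(E_*,\Delta_0)$, we may assume:
\begin{itemize}
\item[$(*)$] $X$ is a compact connected manifold. The class $\Delta$ is additive, is unchanged when $E$ is replaced by a linear disk bundle over $E$, and vanishes when $E=B$.
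\end{itemize}
We will show that $(*)$ implies $\Delta=0$.

\begin{lem}[pushouts]\label{push}
Let $E_1\leftarrow E_0\to E_2$ be maps of smooth bundles over $B\times X$. Their homotopy pushout is equivalent to a smooth bundle $E$ with $\Delta(E)=\Delta(E_1)+\Delta(E_2)-\Delta(E_0)$.
\end{lem}

\begin{proof}
For $i=1,2$ replace $E_i$ by $D(\nu_{E_i})\times D^{N_i}$, with the same large fiber dimension. By general position, the two maps are homotopic to fiberwise embeddings of $E_0$ in the vertical boundaries. Both normal bundles represent $\nu_{E_0}$ and have rank greater than $\dim E_0$, so they are isomorphic. Glue along the tubular neighborhoods.
\end{proof}

\subsection{Homotopy invariance}

We recall Waldhausen's manifold approach \cite[\S1]{W82}; see also \cite{WJR}. A \emph{partition} divides $X\times I$ into a lower part $W$ and an upper part, in a standard way near $\partial X\times I$. Let $\mathcal H(X)$ be the space of partitions in which $W$ is an $h$-cobordism. Let $\mathcal P^m_j(X)$ be the space of those in which $W$ is, up to $h$-cobordism, a collar with $j$ trivial $m$-handles.

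There are three stabilization maps. One adds a trivial handle, one multiplies the lower part by an interval, and one multiplies the upper part by an interval. After passing to the colimit, there is a homotopy fibration
\[
 \mathcal H\to\mathcal P^+\to A(X)_0
\]
whose second map has a left homotopy inverse. So $\mathcal H\to\mathcal P$ is zero on homology in positive degrees.

\begin{lem}[homotopy invariance]\label{hi}
If $E\to E'$ is an equivalence over $B\times X$, then $\Delta(E)=\Delta(E')$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{push} to $E'\leftarrow E\to B\times X$. We get a bundle $W\simeq B\times X$ with $\Delta(W)=\Delta(E')-\Delta(E)$.

Thicken $X$ and $W$ until both are fiberwise parallelizable and $B\times X$ embeds in $\partial W$ with codimension $0$. Then multiply by $D^3$. The rest of the boundary now has the same fundamental group as the fiber of $W$. By duality, $W$ is a bundle of $h$-cobordisms. It is therefore classified by a map from $B$ to $\mathcal H$ of the thickened $X$.

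Evaluating $\Delta$ on lower parts gives a class on each space of partitions. The first two stabilizations preserve this class. The third replaces $W$ by $W\times I$ with a constant piece glued to each end, so it changes the sign. Every $n$-cycle of $B$ bounds in a space of partitions after finitely many stabilizations. Hence $\Delta(W)=0$.
\end{proof}

Call a fibration \emph{smoothable} if it is fiber homotopy equivalent to a smooth bundle with compact fibers. Now $\Delta$ is defined on all smoothable fibrations with a map to $X$, and it is additive for homotopy pushouts. For families of retractive spaces over $X$, it is additive for cofibrations and changes sign under suspension over $X$.

Let $R=\mathbb S[\Omega X]$. Inverting suspension on finite retractive spaces gives the category of finite cell $R$-modules. Since $B$ is finite, any family of such modules, and any map of families, is realized by retractive spaces after finitely many suspensions. Call a family $Y$ of modules \emph{smoothable} if some even suspension has a smoothable realization. Then $\Delta(Y)$ is well defined, and it is additive on cofiber sequences of smoothable families. A bundle $E$ gives the retractive family $E\sqcup(B\times X)$, with the same value of $\Delta$. So it suffices to treat families of modules.

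\begin{lem}[smoothing criterion]\label{crit}
$Y$ is smoothable if and only if its class $[Y]:B\to A(X)$ lifts up to homotopy to $Q(X_+)$.
\end{lem}

\begin{proof}
By \cite[Parts II and III]{DWW}, a fibration over $B$ with finitely dominated fibers $Y_t$ is smoothable if and only if its Euler characteristic lifts from the spaces $A(Y_t)$ to the spaces $Q(Y_{t+})$. Equivalently, it vanishes in the smooth Whitehead spaces of the $Y_t$. After enough suspensions, the retractions $Y_t\to X$ are highly connected. So are the induced maps of Whitehead spaces. The obstruction is then the image of $[Y]$ in the Whitehead space of $X$.
\end{proof}

In particular, if two terms of a cofiber sequence are smoothable, so is the third.

\subsection{Free families}

Call a family \emph{free} if its fibers are free modules $R^j$. Let $F_\infty=\ZZ\times BGL(R)$. The map $F_\infty\to A(X)$ is a plus construction, so it is acyclic.

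\begin{lem}[free families]\label{free}
If $P$ is free and smoothable, then $\Delta(P)=0$.
\end{lem}

\begin{proof}
Let $Z$ be the homotopy pull-back of $F_\infty\to A(X)\leftarrow Q(X_+)$. A map from a finite complex to $Z$ gives a smoothable free family, up to constant summands. So $\Delta$ defines a class in $H^n(Z)$. The classifying map of $P$ lifts to $Z$, so it suffices to show that this class is zero.

Let $C_\infty$ be the stabilization of $\coprod_j(X^j)_{h\Sigma_j}$. It maps compatibly to $F_\infty$ and to $Q(X_+)$, and hence to $Z$. The map $C_\infty\to Q(X_+)$ is a homology equivalence by the Barratt--Priddy--Quillen--Segal theorem. The map $Z\to Q(X_+)$ is acyclic. So $C_\infty\to Z$ is a homology equivalence.

The families classified by $C_\infty$ are finite coverings with a map to $X$. Such a covering becomes a union of copies of the base over a finite covering of the base. So $\Delta$ vanishes on it by $(*)$.
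\end{proof}

\subsection{Resolution lemma}

\begin{lem}[resolution lemma]\label{res}
Let $Y$ be a family of connective finite $R$-modules over a finite complex $B$. There are a finite complex $B'$ and a map $B'\to B$, onto in rational homology, such that over $B'$ some free family $P$ has a map $P\to Y$ which is onto on $\pi_0$.
\end{lem}

\begin{proof}
For $x\in B$, let $\mathcal M_x$ be the space of pairs consisting of a finitely generated free module $P$ and a map $P\to Y_x$. It is an $E_\infty$ monoid under direct sum, which we write multiplicatively. Let $\mathcal I_x\subset\mathcal M_x$ be the union of the components on which the map is onto on $\pi_0$. It is not empty. The spaces $\mathcal I_x$ form a fibration $\mathcal I\to B$. We will show that this is onto in rational homology. A suitable finite subcomplex of $\mathcal I$ is then $B'$.

The zero map $R\to Y_x$ is a section $t$ of $\mathcal M$. Let $s\in\pi_0\mathcal I_x$ and $s'\in\pi_0\mathcal M_x$ have ranks $j$ and $j'$. The map $s'$ factors through $s$. A change of basis in the direct sum therefore gives
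\[
 ss'=st^{j'}.
\]
It follows that
\[
 \epsilon=st^{-j}\in H_0(\mathcal M_x;\QQ)[t^{-1}]
\]
is idempotent and independent of $s$. In particular, it is invariant under $\pi_1B$.

Consider the multiplicative spectral sequence
\[
 H^p(B;H_q(\mathcal M_x;\QQ))\Longrightarrow H_{q-p}\,\Gamma\big(B;C_*(\mathcal M_x;\QQ)\big),
\]
where $\Gamma$ denotes derived sections. Invert the permanent cycle $t$. This commutes with $H^p(B;-)$, since $B$ is finite. A derivation $d$ of a graded commutative ring kills idempotents, because $(1-2\epsilon)d\epsilon=0$ and $(1-2\epsilon)^2=1$. So $\epsilon$ survives. There are only finitely many differentials. Hence, for large $N$, the element $st^N$ is invariant and survives before localization.

We obtain a map of local systems of complexes $\QQ\to C_*(\mathcal M_x;\QQ)$ which represents $st^N$ in each fiber. Project it to the direct summand $C_*(\mathcal I_x;\QQ)$. Since $st^N\in\pi_0\mathcal I_x$, the composite
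\[
 \QQ\to C_*(\mathcal I_x;\QQ)\to\QQ
\]
with the augmentation is the identity. Taking homology over $B$ gives a right inverse of $H_*(\mathcal I;\QQ)\to H_*(B;\QQ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $Y$ be smoothable. After suspension, its fibers are connective and have Tor-amplitude at most $m$, for some $m$. We prove $\Delta(Y)=0$ by induction on $m$, for all bases at once. The facts we use about Tor-amplitude are in \cite[Prop.~7.2.4.23]{Lu}.

If $m=0$, the fibers are projective. Being finite, they are stably free. Add a constant free family and apply Lemma~\ref{free}.

Let $m>0$. By Lemma~\ref{res} we may assume that there is a map $P\to Y$, onto on $\pi_0$, with $P$ free. Pull back the acyclic map $F_\infty\to A(X)$ along $-[P]$, and restrict to a finite subcomplex which carries the homology of the base. Over this new base there is a free family $P'$ such that $[P\oplus P']$ is constant. So $P\oplus P'$ is smoothable by Lemma~\ref{crit}.

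Map $P'$ to $Y$ by zero, and let $Y'$ be the fiber of $P\oplus P'\to Y$. It is smoothable and connective, with Tor-amplitude at most $m-1$. By Lemma~\ref{free} and induction,
\[
 \Delta(Y)=\Delta(P\oplus P')-\Delta(Y')=0.\qedhere
\]
\end{proof}

\subsection{Closed fibers}

Write $DE$ for the fiberwise double, which maps to $X$ through the folding map. The extension formula in the next proof is taken from \cite[\S5]{I08}.

\begin{cor}[transfer theorem for closed fibers]\label{closed}
Let $\delta(E,\phi)\in H^n(B)$ be a characteristic class of bundles with closed fibers. Suppose that
\[
 2\delta(E_1\cup E_2)=\delta(DE_1)+\delta(DE_2),\qquad
 \delta(E\times S^j)=\chi(S^j)\delta(E)\quad(j=1,2).
\]
Then $\delta(E,\phi)=tr\,c(T^vE,\phi)$, where $c$ is the stable class
\[
 c(V,\psi)=\tfrac12\delta(S(V\oplus\RR),\psi)+\tfrac12\delta(S(V),\psi).
\]
\end{cor}

\begin{proof}
Put $\Delta(E)=\frac12\delta(DE)+\frac12\delta(\partial E)$. This extends $\delta$. Since $D(E\times I)=E\times S^1\cup\partial E\times D^2$, we have
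\[
 \delta(D(E\times I))=\tfrac12\delta(DE\times S^1)+\tfrac12\delta(\partial E\times S^2)=\delta(\partial E).
\]
As $\partial(E\times I)=DE$, the class $\Delta$ is stable.

Let $E=E_1\cup_{E_0}E_2$, and write $\partial E_i=E_0\cup A_i$. Then $\partial E=A_1\cup A_2$, and the first hypothesis gives
\[
 \delta(\partial E)+\delta(DE_0)=\delta(\partial E_1)+\delta(\partial E_2).
\]
Add the same identity for $E\times I$. The result is $\Delta(E)+\Delta(E_0\times I)=\Delta(E_1)+\Delta(E_2)$. So $\Delta$ is additive, and Theorem~\ref{C} applies.
\end{proof}

\section{Proof of the Framing Principle}\label{s3}

\begin{enumerate}
\item Framed functions
\item Comparison with higher FR torsion
\item Unframed functions
\end{enumerate}

\subsection{Framed functions}

\begin{thm}[uniqueness of torsion forms]\label{uniq}
If $T,T'$ are torsion forms of weights $\lambda,\lambda'$, then
\[
 T(E)-T'(E)=\frac{\lambda-\lambda'}2\,tr\big(\rk\F\;z_k(T^vE)\big).
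\]
\end{thm}

\begin{proof}
The difference $\delta$ is a class in $H^n(B)$. By naturality over $B\times I$, it depends only on $E$ and the classifying map $E\to X$. By (T1),
\[
 \delta(E_1\cup E_2)+\delta(E_2\cup E_1)=\delta(DE_1)+\delta(DE_2).
\]
Together with (T2), this shows that Corollary~\ref{closed} applies. By (T3), $c(V)=\frac12(\lambda-\lambda')\rk\F\,z_k(V)$ for $V$ oriented of even rank. The general case follows by adding a trivial line and passing to a double cover.
\end{proof}

If $f$ is framed, then $\gamma_f$ is trivial. So Propositions~\ref{an} and~\ref{morse} prove Theorem~\ref{A} for framed $f$.

\subsection{Comparison with higher FR torsion}

In the rest of this section the metric on $\F$ is parallel. Then $b(\F)=0$ and $T_k(f;\F)=T(C_*(f))$.

For an acyclic family $\xi$, the arrow $T(\xi)$ is a cohomology class. It comes from a map of spectra defined on the homotopy fiber in Theorem~\ref{IK}(3), and it restricts to $\pm\reg$ on $K_{n+1}(\CC)$. So, for some $\alpha\in\RR$, the primitive class $\tau_k-\alpha T$ vanishes on the image of $K_{n+1}(\CC)$.

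A primitive real class of positive degree on an infinite loop space is determined by its values on homotopy groups. By the homotopy exact sequence, $\tau_k-\alpha T$ therefore comes from a homomorphism $\pi_nQ(BU(r)^\delta_+)\to\RR$. This is a class $w\in H^n(BU(r)^\delta)$, and
\begin{equation}\label{w}
 \tau_k(\xi)=\alpha T(\xi)+p_*w(\F)\qquad(\xi\text{ acyclic}).
\end{equation}

Now let $(E,\F)$ be admissible. Taking $r$ copies of $C_*(f)$, we may assume that its homology is free over $M_r(\CC)$. The cone construction \cite[\S3.1]{I05} makes this family acyclic by successively coning off constant families whose homology injects, starting in the top degree. Such a step does not change $\tau_k$, by the Splitting Lemma \cite[\S3.3]{I05}. It does not change $p_*w$. It does not change $[T+u(H)]$, by additivity of $T$, Lemma~\ref{add} and the definition of $u$. Hence
\begin{equation}\label{w2}
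 \tau_k(C_*(f))=\alpha\,[T_k(f;\F)+u(H)]+tr\,w(\F).
\end{equation}

\begin{prop}[identification of $T_k$]\label{ident}
We have $\alpha=1$, and $tr\,w(\F)=0$ for admissible $(E,\F)$ with closed fibers. Thus $\tau_k(C_*(f))=[T_k(f;\F)+u(H)]$.
\end{prop}

\begin{proof}
Take $f$ framed. By (\ref{w2}) and the framed case of Theorem~\ref{A},
\begin{equation}\label{w3}
 \tau_k(E;\F)=\alpha\Big(\tau_k^{an}(E;\F)+\frac r2\,tr\,z_k(T^vE)\Big)+tr\,w(\F).
\end{equation}
If $\dim M$ is odd, then $tr=0$ in real cohomology. Take the Hopf circle bundle over $\CC P^k$ modulo $\ZZ/3$, with $r$ copies of a nontrivial character. Its FR torsion is nonzero, by the polylogarithm formula \cite[\S3.7]{I05}. It equals $\tau_k^{an}$ by \cite[Thm.~0.2]{PZZ2}. So $\alpha=1$.

Now let $\dim M$ be even. The vertical orientation cover is admissible by Poincar\'e duality, and passing to it doubles $tr\,w(\F)$. So we may assume that the fibers are oriented. Then $\T_k=0$. The Hodge star identifies $H$ with $\overline H{}^*$, preserving parity, so $u(H)=0$ by (\ref{udual}). Thus $\tau_k^{an}=0$.

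On the other side, we argue as in \cite[\S6.2]{I05} and add the equations (\ref{FP}) for $f$ and $-f$. The two torsion terms cancel by the involution property \cite[\S3.1]{I05}, and $\gamma_f\oplus\gamma_{-f}$ is stably $T^vE|\Sigma(f)$. So $2\tau_k(E;\F)=r\,tr\,z_k(T^vE)$. Now (\ref{w3}) gives $tr\,w(\F)=0$.
\end{proof}

Equation (\ref{w3}) is now Theorem~\ref{B}.

\subsection{Unframed functions}

We finish the proof of Theorem~\ref{A}, with no assumption on the monodromy. We use the acyclic comparison complex of \cite[\S5.4]{I05}.

Let $f_0$ be framed. Choose a Morse function $g$ on $I$ which increases from its minimum at $0$ to its maximum at $1$, except between a local maximum $y_1$ and a local minimum $y_0$. Choose a path of functions $f^y$ on $E$ which equals $f$ near $y_1$, equals $f_0$ near $y_0$, and is zero near the ends. For large $K$,
\[
 h(x,y)=Kg(y)+f^y(x)
\]
is a fiberwise oriented GMF on $(E\times I,E\times0)$. Its complex is acyclic. It has the subfunctor $C_*(f_0)$ with quotient $\Sigma C_*(f)$ \cite[\S3.5]{I05}, and the connecting map in homology is $\pm1$.

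The push-down of $w(\F)$ from $\Sigma(h)$ is $tr\,w(\F)-tr\,w(\F)=0$. So (\ref{w}) gives
\[
 \tau_k(C_*(h))=T_k(f_0;\F)-T_k(f;\F).
\]
The pair $(E\times I,E\times0)$ is acyclic and has torsion zero. So the relative form of (\ref{FP}) applies to it, and gives
\[
 0=\tau_k(C_*(h))-r\,p_*z_k(\gamma_f).
\]
The sign comes from the shift of index at $y_1$. Therefore
\[
 T_k(f_0;\F)=T_k(f;\F)+r\,p_*z_k(\gamma_f).
\]
Together with the framed case, this proves Theorem~\ref{A}.\qed

\section{Application to Lott's conjecture}\label{s4}

\begin{enumerate}
\item The defect formula
\item Inverting $2$
\item The counterexample
\end{enumerate}

\subsection{The defect formula}

We now use all degrees $k\ge0$ at once. An element $x\in\overline K{}^0_\Lambda(E)$ is represented by a virtual local system of finitely generated $\Lambda$-modules, a metric on its complexification $\F$, and an arrow $\eta:b(\F)\to0$. These data give a class in $\mathbb F^0_\Lambda(E)$. By Lemma~\ref{add}, this respects Lott's relations for exact sequences. For number rings that fact is due to Bunke and Tamme \cite{BT}.

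By \cite[Def.~9]{L}, $p_!x$ is the fiberwise cohomology with the trivialization $\int e\wedge\eta-\T$. By the Dwyer--Weiss--Williams homotopy, $tr\,x$ is the same $K$-theory class with the trivialization $\Theta=\int e\wedge\eta-T^{sm}$. Hence
\[
 p_!x-tr\,x=a(T^{sm}-\T).
\]
The degree $0$ term is pulled back from a point. Its image under $a$ is zero, since Lott proved the conjecture over a point \cite[Prop.~11]{L}. In positive degrees, apply Theorem~\ref{uniq} to Propositions~\ref{an} and~\ref{sm}. This gives the formula in Theorem~\ref{D}. Its right side vanishes if $r=0$ or $\dim M$ is odd.

\subsection{Inverting $2$}

Let $\Phi$ be the homotopy fiber of the unit $\mathbb S\to K(\ZZ)$. For $k>0$ the regulator has a unique null-homotopy on $\mathbb S$. This gives a map $\varrho:\Phi\to\prod_{k>0}\Sigma^{2k}H\RR$, which restricts to $\pm\reg$ on $\Omega K(\ZZ)$.

Let $V$ be an oriented bundle of positive even rank over a finite complex $Y$. By the Thom isomorphism, the integral cochains of $S(V\oplus\RR)\to Y$ form a constant family. The Dwyer--Weiss--Williams homotopy therefore gives a natural class
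\[
 y(V)\in\Phi^0(Y)\quad\text{lifting}\quad tr(1)-2\in\pi^0(Y).
\]
We normalize it to vanish over points. The analytic torsion of this sphere bundle is zero. So Theorem~\ref{uniq} gives
\begin{equation}\label{y}
 \varrho\,y(V)=\pm T^{sm}(S(V\oplus\RR))=\pm z(V).
\end{equation}

We have $tr(1)=1+\chi$, where $\chi\in\pi^0(Y)$ is the trace of the identity of the fiberwise spectrum $S^V$. This spectrum is invertible, and its inverse is its dual, which has the same trace. So $\chi^2=1$. It follows that $(\chi-1)^{N+1}=(-2)^N(\chi-1)$. But $\chi-1$ is nilpotent, since it vanishes over points. So $2^N(\chi-1)=0$ for large $N$.

Thus $2^Ny(V)$ comes from $K(\ZZ)^{-1}(Y)$, and $2^Nz(V)$ lies in the image of the regulator. Take $V=T^vE\oplus T^vE$, tensor with a fiber of the local system, and apply the transfer. We find that $2^{N+1}r\,tr\,z(T^vE)$ is the regulator of an element of $K(\Lambda)^{-1}(B)$. So it is killed by $a$, as claimed.

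\subsection{The counterexample}

Let $V$ be the real $4$-plane bundle underlying the quaternionic Hopf bundle over $S^4$. It generates $\pi_4BSO$ and has $p_1(V)=\pm2$. So $\langle z(V),[S^4]\rangle=\pm\zeta(3)$.

\begin{lem}[indivisibility]\label{odd}
$\zeta(3)\in\reg K_5(\ZZ)$, but $\frac12\zeta(3)\notin\reg K_5(\ZZ)$.
\end{lem}

\begin{proof}
Since $\pi_4^s=\pi_5^s=0$, we have $\pi_4\Phi=K_5(\ZZ)$. This group has rank one by Borel's theorem. By (\ref{y}) it suffices to show that $y(V)$ is not divisible by $2$ modulo torsion. Let $Y$ be a finite $6$-skeleton of $BSO(6)$. The universal bundle gives a map $y:Y\to\Omega^\infty\Phi$. By (\ref{y}) we may replace $V$ by $V\oplus\RR^2$.

First, $y$ is nonzero on $\pi_2$. Let $\Phi'$ be the fiber of $A(*)\to K(\ZZ)$. The image of $y$ in $\Phi'$ is the $A$-theory class of the oriented spherical fibration. So it is the composite
\[
 Y\to BSO\to BSG\to\Omega^\infty\Phi'.
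\]
The map $BSO\to BSG$ is an isomorphism on $\pi_2=\ZZ/2$. So is the last map, by Waldhausen's computation of the first relative group of the linearization \cite[Prop.~1.2]{W78}.

Now complete at $2$. By \cite{We,RW}, $K(\ZZ)$ is the fiber of
\[
 ko\xrightarrow{\psi^3-1}bspin\xrightarrow{c}bsu.
\]
The unit factors through the fiber $j$ of the first map, and $\mathbb S\to j$ is an isomorphism on $\pi_i$ for $i\le5$. The fiber of $j\to K(\ZZ)$ is the desuspension of the fiber of $c$. By Wood's cofibration $\Sigma ko\to ko\to ku$, it is $bso$. We obtain a map $\Phi\to bso^\wedge_2$ which is a $2$-adic isomorphism on $\pi_2$ and $\pi_4$.

The composite $g:Y\to BSO^\wedge_2$ is thus an isomorphism on $\pi_2$, so $g^*w_2=w_2$. Write $g^*p_1=mp_1$ with $m\in\ZZ_2$. Since $p_1\equiv w_2^2\ne0$ modulo $2$, the number $m$ is odd. Evaluating on $S^4$, we see that $g$ is multiplication by $m$ on $\pi_4$. This proves the lemma.
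\end{proof}

Let $E$ be the real projective bundle of $V\oplus\RR$, with fiber $\RR P^4$. Let $x$ be the constant local system $\ZZ$ with its standard metric and $\eta=0$. On the double cover of $E$, the bundle $T^vE$ is stably the pull-back of $V$. Since $\chi(\RR P^4)=1$, we get $tr\,z(T^vE)=z(V)$. Hence
\[
 p_!x-tr\,x=a\big(\tfrac12z(V)\big).
\]
The kernel of $a$ on $H^4(S^4)$ is $\reg K_5(\ZZ)$. By Lemma~\ref{odd} the element has order exactly $2$. This completes the proof of Theorem~\ref{D}.\qed

\begin{rem}[transfer index conjecture]
Give the fibers the round metric. Their cohomology groups and $L^2$ metrics are then constant over $S^4$. The class $tr\,x$ is also constant, since $\pi_4^s=0$. So the counterexample says exactly that
\[
 \int_{S^4}\T_2(E;\CC)\notin\reg K_5(\ZZ).
\]
This statement does not depend on the choice of a natural map $\overline K{}^0_\ZZ\to\mathbb F^0_\ZZ$ compatible with $a$. The transfer index conjecture implies Lott's identity \cite[Prop.~5.16]{BuG}, so it fails for this bundle too.
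\end{rem}

\begin{rem}[cases not treated]
Theorem~\ref{A} does not cover an unframed function together with a nonparallel metric. Also, the fiber in the counterexample is not orientable. I do not know whether the defect in Theorem~\ref{D} can be nonzero for oriented fibers.
\end{rem}

\end{document}
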